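\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\pa}{\partial}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fT}{\mathfrak T}
\newcommand{\bj}{\mathbf j}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{{\rm dist}}
\newcommand{\ad}{{\rm ad}}

\begin{document}

\title{\bf Almost global stability of periodic multi-solitons of the KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
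\maketitle

\noindent
{\bf Abstract.}
We prove that almost every finite gap torus of the periodic KdV equation, of any amplitude, is orbitally stable for times $\e^{-r}$, with $r$ arbitrary, under smooth Hamiltonian perturbations of size $\e$. The perturbation may be quasi-linear and may depend on $x$, and the result holds in $H^s$ for $s\gtrsim r^4$. For semilinear perturbations it also holds in the energy space $H^1$, for every $r$. Without the explicit bound on $s$, both results hold outside a set of tori of Hausdorff codimension one, and this codimension is optimal. The best stability time known before was $\e^{-2}$, obtained by Kappeler and Montalto for semilinear perturbations and large $s$.

\tableofcontents

\section{Introduction}

The Korteweg-de Vries (KdV) equation
\begin{equation}\label{kdv}
\pa_t u=-\pa_x^3u+6u\pa_xu,\qquad x\in\T_1:=\R/\Z,
\end{equation}
is an integrable Hamiltonian PDE. Its periodic multi-solitons, or finite gap solutions, can have any amplitude and fill out finite dimensional invariant tori. By KAM theory many of these tori survive small Hamiltonian perturbations \cite{Kuk,KP,BKM}, but this gives no information on solutions which merely start near a torus. Kappeler and Montalto \cite{KM} proved that for a semilinear perturbation of size $\e$ and for most tori, solutions starting $\e$-close to the torus remain $O(\e)$-close for times of order $\e^{-2}$. They considered longer times unlikely in this generality, in view of the nontrivial integer solutions of $j_1^3+j_2^3+j_3^3+j_4^3=0$, and they left the quasi-linear case open (\cite{KM}, Comments (iii), (iv) on Theorem 1.1).

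\medskip

Our purpose is to reach every power of $1/\e$, also for quasi-linear perturbations. We consider
\begin{equation}\label{eq}
\pa_tu=X(u):=\pa_x\nabla H_\e(u),\qquad H_\e:=H^{kdv}+\e P_f,
\end{equation}
where $\nabla$ is the $L^2$-gradient, $f\in C^\infty(\T_1\times\R^2,\R)$, and
$$
H^{kdv}(u):=\int_0^1\big(\tfrac12u_x^2+u^3\big)dx,\qquad P_f(u):=\int_0^1f(x,u,u_x)\,dx .
$$
The perturbation is called {\em semilinear} if $f$ does not depend on $u_x$. The phase spaces are the spaces $H^s_0$ of real functions on $\T_1$ with mean zero and finite norm $\|u\|_s=(\sum\la n\ra^{2s}|\widehat u_n|^2)^{1/2}$, where $\la n\ra:=\max\{1,|n|\}$.

To state the results we need the actions $I_n\ge0$ and the frequencies $\omega_n=\pa H^{kdv}/\pa I_n$, $n\ge1$, of \eqref{kdv}, which are recalled in Section \ref{s2}. Fix a finite set $S_+\subset\N$ with $d\ge1$ elements. For $\mu\in\R^{S_+}_{>0}$, the set
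$$
\fT_\mu:=\{q\in H^0_0:\ I_n(q)=\mu_n\ \ \forall n\in S_+,\quad I_n(q)=0\ \ \forall n\notin S_+\}
$$
is a $d$-dimensional torus of smooth functions. We write $\omega_j(\mu)$, $j\ge1$, for the frequencies on $\fT_\mu$, and $\omega:=(\omega_n(\mu))_{n\in S_+}$. For a finitely supported sequence of integers $k=(k_j)_{j\ge1}$, let $|k|_*:=\sum j|k_j|$.

\begin{definition}\label{dioph}
For $n,\tau\in\N$, let ${\rm D}(n,\tau)$ be the set of $\mu\in\R^{S_+}_{>0}$ for which there is $\gamma>0$ so that
$$
\dist\Big(\sum_jk_j\omega_j(\mu),\,8\pi^3\Z\Big)\ge\gamma|k|_*^{-\tau}
$$
for all $k\ne0$ with at most $n$ nonzero entries. We set $\Xi_*:=\bigcap_n\bigcup_\tau{\rm D}(n,\tau)$.
\end{definition}

\begin{theorem}\label{T1}
Let $\mu\in\Xi_*$ and $r\in\N$. There exists $s_*=s_*(r,\mu)$ so that for any $f\in C^\infty(\T_1\times\R^2)$ and any integer $s\ge s_*$ there are $\e_0,C>0$ with the following property. If $0<\e\le\e_0$, $u_0\in H^s_0$, and $\dist_{H^s}(u_0,\fT_\mu)\le\e$, then \eqref{eq} has a unique solution
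$$
u\in C^0([-\e^{-r},\e^{-r}],H^s_0)\cap C^1([-\e^{-r},\e^{-r}],H^{s-3}_0)
$$
with $u(0)=u_0$, and
$$
\dist_{H^s}(u(t),\fT_\mu)\le C\e,\qquad\forall\,|t|\le\e^{-r}.
$$
Almost every $\mu$ is in $\Xi_*$ and allows the choice $s_*=C_0r^2(r+d)^2$, where $C_0$ is an absolute constant.
\end{theorem}

For semilinear perturbations we obtain all $r$ in one fixed space. By a {\em finite energy solution} on a compact interval $J\ni0$ we mean a distributional solution $u\in L^\infty(J,H^1_0)\cap C^0(J,H^0_0)$ of \eqref{eq} with $H_\e(u(t))\le H_\e(u(0))$ for all $t\in J$.

\begin{theorem}\label{T2}
Let $\mu\in\Xi_*$, $r\in\N$, and let $f=f(x,u)$ be smooth. There are $\e_0,C>0$ so that for $0<\e\le\e_0$ and $u_0\in H^1_0$ with $\dist_{H^1}(u_0,\fT_\mu)\le\e$, equation \eqref{eq} has a finite energy solution on $[-\e^{-r},\e^{-r}]$ with $u(0)=u_0$. Every finite energy solution with this initial value, defined on a subinterval $J$, satisfies
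$$
\dist_{H^1}(u(t),\fT_\mu)\le C\e,\qquad\forall\,t\in J.
$$
\end{theorem}

\begin{theorem}\label{T3}
$(i)$ The set $\R^{S_+}_{>0}\setminus\Xi_*$ has Hausdorff dimension at most $d-1$. Almost every $\mu$ belongs to ${\rm D}(n,8n^2)$ for all $n$.

\noindent
$(ii)$ If $\omega(\mu)\cdot\ell=0$ for some $\ell\in\Z^{S_+}\setminus\{0\}$, then there is a smooth $f(x,u)$ for which the conclusions of Theorem \ref{T1} (with any $s\ge4$) and of Theorem \ref{T2} fail already for $r=1$. The set of these $\mu$ is nonempty and has Hausdorff dimension $d-1$.
\end{theorem}

\noindent
{\bf Comments on Theorems \ref{T1}--\ref{T3}}

\smallskip\noindent
$(i)$ {\em Comparison with \cite{KM}.} For almost every torus, the stability statement of \cite[Theorem 1.1]{KM} corresponds to the case $r=2$, $f=f(x,u)$ of Theorem \ref{T1}. We impose nonresonance conditions of all orders, whereas \cite{KM} imposes them up to order three. We do not assume conservation of momentum, and no initial data near the torus are excluded.

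\smallskip\noindent
$(ii)$ {\em Resonances of order four and higher.} An integer relation between cubes is a resonance only for the leading terms $(2\pi j)^3$ of the frequencies. We show that the functions $1,\omega_1(\mu),\omega_2(\mu),\dots$ are linearly independent. No result on Diophantine equations is needed.

\smallskip\noindent
$(iii)$ {\em What remains open.} For a fixed large $s$ and almost every $\mu$, Theorem \ref{T1} gives the time $\e^{-cs^{1/4}}$. We do not know whether all powers of $1/\e$ can be reached for a fixed $s>1$. Theorem \ref{T2} does not assert uniqueness.

\medskip\noindent
{\em Notations and terminology.}
We set $S^\bot:=\Z\setminus(S_+\cup(-S_+)\cup\{0\})$, $S^\bot_+:=S^\bot\cap\N$, $\omega_{-j}:=-\omega_j$, and $\omega_j^*:=\omega_j-(2\pi j)^3$. A sequence $(w_j)$ is identified with the function $\sum w_je^{2\pi\ii jx}$. The subspace of $H^\sigma_0$ with Fourier modes in $S^\bot$ is denoted by $H^\sigma_\bot$, and $\Pi_M$ is the projector onto the modes $|j|\le M$. Constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $f,\mu,r,s$, on degrees of polynomials, and on numbers of derivatives. They never depend on $\e$, $t$, or the truncation parameters $M$, $N$. The parameter $\e$ is always sufficiently small.

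\medskip\noindent
{\em Overview of the proofs.}
In Section \ref{s2} we write \eqref{eq} in Birkhoff coordinates. In Section \ref{s3} a formal normal form procedure turns the low actions into polynomials which are conserved up to a high power of $\e$. For Theorem \ref{T1} these control the modes $|j|\le N$, where $N$ is a small power of $1/\e$. The modes $|j|>N$ are controlled in Section \ref{s4}, without small divisors, by pairing $u$ with WKB solutions of the adjoint linearized equation. For Theorem \ref{T2} the high modes are controlled by the energy. The difficulty there is that every Poisson bracket costs a derivative. We recover it from the dispersion, after treating the $L^2$ norm of the normal component as a separate variable. The two stability theorems are proved in Section \ref{s5}. The linear independence of the frequencies is proved in Section \ref{s6} by letting a cnoidal wave degenerate to a soliton, and Theorem \ref{T3} is deduced in Section \ref{s7}.

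\medskip\noindent
{\em Related work.}
Huang \cite{Hu} recently proved stability estimates for all finite gap tori, including the resonant ones, with distance $\e^\delta$, $\delta<1/4$, on times of order $\e^{-1}$, together with conditional estimates on longer intervals. For the Benjamin-Ono equation, Bambusi and G\'erard \cite{BaGe} obtained exponential times for analytic perturbations with bounded vector field. Small solutions are treated in \cite{BG2} for generalized KdV equations and in \cite{MP} for NLS. Nonresonance of combinations of KdV frequencies with at most two normal frequencies is part of the KAM theory in \cite{Kuk,KP}. Arithmetic questions related to \cite{KM} are studied in \cite{KK}.

We use several known ideas. Normal forms with an $\e$-dependent truncation appear in \cite{Bam,BaGr}, and small divisors with a polynomial loss in the largest index appear in \cite{DS,BD,BMM}. The almost invariance of high frequencies is in the spirit of \cite{Bou2} and of the para-differential reductions in \cite{BD,BMM,KM}. The phase in Section \ref{s4} is the change of variable of \cite{BBM}. The strategy of controlling low modes by a normal form and high modes by the energy is due to Bernier and Gr\'ebert \cite{BG1}, as is the argument of Lemma \ref{strong}. The weights and the renormalization in Subsection \ref{ss33} are modeled on Bourgain's Fourier restriction method \cite{Bou1}.

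\section{The perturbed equation in Birkhoff coordinates}\label{s2}

The Poisson bracket is $\{F,G\}=\int_0^1\nabla F\,\pa_x\nabla G\,dx$, so that $\dot F=\{F,H_\e\}$. We use the following known results. For $(i)$ see \cite{KP,KMT} and \cite[Theorem 1.1]{KMol}, for $(ii)$ see \cite{KST}, and for $(iii)$ see \cite[Theorem 1.2]{KMol}.

\begin{theorem}\label{birk}
$(i)$ There is a map $\Phi:u\mapsto(w_n)_{n\ne0}$ which is a real analytic diffeomorphism of $H^\sigma_0$ for every integer $\sigma\ge-1$. One has $\{w_n,w_{-n}\}=2\pi\ii n$, and all other brackets of coordinates vanish. The Hamiltonian $H^{kdv}$ is a function of the actions $I_n=w_nw_{-n}/(2\pi n)$, $n\ge1$, and $\frac12\int_0^1u^2dx=\sum2\pi nI_n$.

\noindent
$(ii)$ For every integer $\sigma\ge0$, the map $\Phi^{-1}-{\rm Id}:H^\sigma_0\to H^{\sigma+1}_0$ is real analytic.

\noindent
$(iii)$ The map $I\mapsto(\omega^*_n(I))_{n\ge1}\in\ell^\infty$ is real analytic on the closed positive quadrant of the space with norm $\sum n|I_n|$, and $\omega^*_n=O(1/n)$ locally uniformly.
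\end{theorem}

Fix $\mu$. For $n\in S_+$ write $w_n=\sqrt{2\pi n(\mu_n+y_n)}\,e^{\ii\theta_n}$, and from now on let $w:=(w_j)_{j\in S^\bot}$. This defines a chart $u=\Psi(\fx)$, $\fx=(\theta,y,w)$, on
$$
\mathcal V^\sigma:=\{\fx\in\T^{S_+}\times\R^{S_+}\times H^\sigma_\bot:\ |\fx|_\sigma<\delta\},\qquad|\fx|_\sigma:=|y|+\|w\|_\sigma,\qquad\T:=\R/2\pi\Z .
$$
Since the torus is compact, we can choose $\delta>0$, independently of $\e$, so that the finitely many derivatives which we estimate on $\mathcal V^\sigma$ are bounded there. The tangent space is $E_\sigma:=\R^{S_+}\times\R^{S_+}\times H^\sigma_\bot$, and $\Pi_M$ acts on the last component. The quantity $|\fx|_\sigma$ is comparable to $\dist_{H^\sigma}(\Psi(\fx),\fT_\mu)$. With $q_\theta:=\Psi(\theta,0,0)$ we write
\begin{equation}\label{v}
\Psi(\fx)=q_\theta+w+v(\fx).
\end{equation}
Then $v(\theta,0,0)=0$, and $v$ is analytic as a map $\mathcal V^\sigma\to H^{\sigma+1}_0$, $\sigma\ge0$, and as a map $\mathcal V^{-1}\to H^{-1}_0$. The bracket reads
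$$
\{F,G\}=\pa_\theta F\cdot\pa_yG-\pa_yF\cdot\pa_\theta G+\sum_{j\in S^\bot}2\pi\ii j\,\pa_{w_j}F\,\pa_{w_{-j}}G=\dd F[X_G].
$$
Up to a constant, $H_\e\circ\Psi$ equals
$$
\mathcal H=\mathcal N+\mathcal K+\e\mathcal P,\qquad\mathcal N:=\omega\cdot y+\sum_{j\in S^\bot_+}\omega_j(\mu)I_j,\qquad\mathcal P:=P_f\circ\Psi .
$$
Here $\mathcal K$ is a function of the actions with gradient $\omega^*(I)-\omega^*(\mu)$, and $\mathcal K=O(|y|^2+\|w\|_0^4)$. We set $\mathcal P_0(\theta):=\mathcal P(\theta,0,0)$ and $Y:=X_{\mathcal K+\e\mathcal P}$.

\begin{lemma}\label{Y}
$(i)$ For any integer $\sigma\ge4$, the map $Y:\mathcal V^\sigma\to E_{\sigma-3}$ is smooth.

\noindent
$(ii)$ In the semilinear case, $Y:\mathcal V^1\to E_0$ is smooth and $\|Y(\fx)-Y(\Pi_M\fx)\|_{E_{-1/2}}\lesssim M^{-1/2}$.

\noindent
$(iii)$ Let $u$ be a solution as in Theorem \ref{T1} or a finite energy solution, close to $\fT_\mu$ in $H^s$, respectively $H^1$. Then each coordinate of $\fx(t)=\Psi^{-1}(u(t))$ is Lipschitz, and $\dot\fx=X_{\mathcal N}(\fx)+Y(\fx)$ holds coordinatewise for almost every $t$.
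\end{lemma}

\begin{proof}
By Theorem \ref{birk}$(iii)$, $X_{\mathcal K}:\mathcal V^\sigma\to E_\sigma$ is smooth for $\sigma\ge0$. Moreover $X_{\mathcal P}=\dd\Psi^{-1}(u)[\pa_x\nabla P_f(u)]$ with $u=\Psi(\fx)$. This gives the smoothness claims.

In the semilinear case, the differential of $\pa_xf_u(x,u)$ is bounded from $H^0_0$ to $H^{-1}_0$. Since $\Psi^{-1}$ is analytic near $\fT_\mu$ in $H^{-1}_0$, it follows that $\|\dd Y[\widehat w]\|_{E_{-1}}\lesssim\|\widehat w\|_0$ on $\mathcal V^1$. Thus $Y(\fx)-Y(\Pi_M\fx)$ is $O(1/M)$ in $E_{-1}$ and $O(1)$ in $E_0$, and $(ii)$ follows by interpolation.

For solutions in $C^1(H^{s-3}_0)$, item $(iii)$ is the chain rule. For finite energy solutions, note that $\pa_x\nabla w_n=-2\pi\ii n\,\pa_{w_{-n}}\Phi^{-1}$, since $\Phi$ is canonical. Hence $\nabla w_n:H^1_0\to H^2$ is continuous, and bounded near $\fT_\mu$. As $u_t\in L^\infty(H^{-2})$, we may apply the chain rule to $w_n(\Pi_Ku(t))$ and let $K\to\infty$ by dominated convergence.
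\end{proof}

\section{Normal form steps and approximate integrals}\label{s3}

In this section $\mu\in\Xi_*$ and $r\in\N$ are fixed, and
\begin{equation}\label{param}
R:=8(r+4),\qquad\mu\in{\rm D}(d+R,\tau),\qquad\kappa:=R(\tau+5).
\end{equation}

\subsection{Construction}

Let $\max S_+\le n_0\le M$. We work on the finite dimensional symplectic manifold $\{w=\Pi_Mw\}$ with formal series
\begin{equation}\label{series}
F=\sum F_{a\alpha\ell\bj}\,\e^ay^\alpha e^{\ii\ell\cdot\theta}w_{\bj},\qquad\bj=(j_1,\dots,j_n),\quad w_\bj:=w_{j_1}\cdots w_{j_n},
\end{equation}
whose coefficients are symmetric in $\bj$ and decay rapidly in $\ell\in\Z^{S_+}$. A monomial in \eqref{series} has {\em degree} $a+|\alpha|+n$, {\em weight} $3a+2|\alpha|+n$, and {\em divisor}
$$
\omega\cdot\ell+\omega_{j_1}+\dots+\omega_{j_n}=\sum_{j\ge1}k_j\omega_j .
$$
Here $k_j=\ell_j$ for $j\in S_+$, and otherwise $k_j$ is the number of entries $j$ of $\bj$ minus the number of entries $-j$. We call the monomial {\em neutral} if $k_j=0$ for all $j\le n_0$. Let $\mathcal LF$ be obtained from $F$ by deleting the neutral monomials and dividing each of the others by $\ii$ times its divisor. Then $F+\{\mathcal N,\mathcal LF\}$ is the neutral part of $F$.

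The bracket of terms of weights $p$ and $p'$ has weight $p+p'-2$. Let $\mathcal H^{(2)}$ be the Taylor series of the restriction of $\mathcal H$. It consists of $\mathcal N$ and terms of weight at least three. With $\ad_\chi:=\{\cdot,\chi\}$, and with $F_p$ denoting the part of weight $p$ of $F$, we define
$$
\chi_p:=\mathcal L\mathcal H^{(p-1)}_p,\qquad\mathcal H^{(p)}:=e^{\ad_{\chi_p}}\mathcal H^{(p-1)}\quad(3\le p\le R),\qquad\mathcal T:=e^{-\ad_{\chi_3}}\cdots e^{-\ad_{\chi_R}}.
$$
Then $\mathcal H^{(R)}$ is neutral up to weight $R$. The operator $\mathcal T$ preserves products and brackets, and $\mathcal T\mathcal H^{(R)}=\mathcal H^{(2)}$. Since $\mathcal N+\mathcal K$ is neutral, every $\chi_p$ is divisible by $\e$.

If $G$ is a linear combination of the $y_n$, $n\in S_+$, and the $I_j$, $j\in S^\bot_+$, $j\le n_0$, we denote by $\widetilde G$ the part of $\mathcal TG$ of weight at most $R$. Along solutions it is evaluated at $\Pi_M\fx(t)$.

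\begin{lemma}\label{first}
There are maps $g:\T^{S_+}\to\R^{S_+}$ and $g^\bot:\T^{S_+}\to H^\sigma_\bot$, bounded uniformly in $M$ and $n_0$ for every $\sigma$, so that
$$
\widetilde y=y+\e g(\theta)+\e\,(\text{terms of degree}\ge1),\qquad\widetilde I_j=I_j(w+\e g^\bot(\theta))+\e\,(\text{terms of degree}\ge2).
$$
Moreover $\omega\cdot g=\mathcal P_0-\la\mathcal P_0\ra_\theta$, where $\la\cdot\ra_\theta$ denotes the mean.
\end{lemma}

\begin{proof}
We have $\chi_3=\e\mathcal L\mathcal P_0$. Functions of $\theta$ commute with each other, so $\chi_4=\e\mathcal L(\dd_w\mathcal P(\theta,0,0)[w])$. The terms of degree one in $\mathcal Ty-y$ and $\mathcal Tw-w$ have weight three. They are $\e g:=-\{y,\chi_3\}$ and $\e g^\bot:=-\{w,\chi_4\}$. The divisors involved are $\gtrsim(\la\ell\ra\la j\ra)^{-\tau}$, and $X_{\mathcal P}(\theta,0,0)$ is smooth with values in every $E_\sigma$. This gives the bounds. The formula for $\widetilde I_j$ holds because $\mathcal T$ preserves products. Finally, $\e\,\omega\cdot g=-\{\mathcal N,\chi_3\}=\e(\mathcal P_0-\la\mathcal P_0\ra_\theta)$.
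\end{proof}

\begin{lemma}\label{drift}
Let $B$ be a bound for the derivatives of order at most $R+1$ in $(y,w,\e)$ of $\dd\widetilde G[\Pi_MY]$ on $\Pi_M\mathcal V^\sigma\times[0,1]$. Along a solution with $|\fx|_\sigma\le\e^{1/3}$,
\begin{equation}\label{drifteq}
\Big|\frac d{dt}\widetilde G\Big|\lesssim\e^{R/8}B+\big|\dd\widetilde G\big[\Pi_M\big(Y(\fx)-Y(\Pi_M\fx)\big)\big]\big| .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{Y}$(iii)$, it suffices to bound $\{\widetilde G,\mathcal H\}$ at a point with $w=\Pi_Mw$. Since $G$ commutes with neutral monomials, $\{\mathcal TG,\mathcal H^{(2)}\}=\mathcal T\{G,\mathcal H^{(R)}\}$ contains only weights larger than $R$. So does the Taylor series of $\{\widetilde G,\mathcal H\}$.

Write $(y,w,\e)=(\lambda_0^2y',\lambda_0w',\lambda_0^3\e')$ with $\lambda_0=\e^{1/8}$, so that $y',w',\e'$ are small. The function $\lambda\mapsto\{\widetilde G,\mathcal H\}(\theta,\lambda^2y',\lambda w',\lambda^3\e')$ is $O(\lambda^{R+1})$ at $0$. The term $\{\widetilde G,\mathcal N\}$ contributes to it a polynomial in $\lambda$ of degree at most $R$. Hence its derivative of order $R+1$ is $O(B)$ on $[0,1]$, and its value at $\lambda_0$ is $O(\lambda_0^{R+1}B)$.
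\end{proof}

\subsection{Estimates in high Sobolev norms}

\begin{proposition}\label{low}
Let $s\ge8\kappa(r+4)+8$ and $N:=\lceil\e^{-1/(16\kappa)}\rceil$. Assume that a solution on $[0,T]$, $T\le\e^{-r}$, satisfies $|\fx(0)|_s\lesssim\e$ and $|\fx(t)|_s\le\e^{1/3}$. Then
$$
|y(t)|+\|\Pi_Nw(t)\|_s\lesssim\e+\e^{3/8}|\fx(t)|_s,\qquad\forall\,t\in[0,T].
$$
\end{proposition}

\begin{proof}
Take $n_0=M=N^4$, so that $M^\kappa\lesssim\e^{-1/4}$. Let $\sigma\in\{4,s\}$ and use the coordinates $\theta$, $y$, $|j|^\sigma w_j$. We say that a polynomial, or a polynomial vector field, has {\em exponent} $e$ if its coefficients in these coordinates are $O(M^e\la\ell\ra^{-b})$ for every $b$. The following rules hold for terms of weight at most $R$.

(a) The Taylor coefficients of $\Pi_MY$ have exponent $3$, by Lemma \ref{Y}$(i)$.

(b) If $X_F$ has exponent $e$, then $X_{\mathcal LF}$ has exponent $e+\tau$. Indeed, each coefficient of $X_F$ comes from a single monomial of $F$, and the divisors of non-neutral monomials are $\gtrsim(M\la\ell\ra)^{-\tau}$.

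(c) If $X_\chi$ has exponent $e$, then $\ad_\chi$ raises the exponent of a polynomial, and the one of its Hamiltonian vector field, by at most $e+1$. Indeed, there are $O(M)$ coordinates to sum over.

Put $\nu:=\tau+4$. Recall that $-\{\mathcal N,\chi_p\}$ is a part of $\mathcal H_p^{(p-1)}$. By induction on $k$, the vector field of $\mathcal H^{(k)}_p$, $3\le p\le R$, has exponent $(p-2)\nu-\tau-1$, and $X_{\chi_p}$ has exponent $(p-2)\nu-1$. In other words, $\ad_{\chi_p}$ raises the weight by $p-2$ and the exponent by $(p-2)\nu$. So if $G$ has exponent $0$, then $\widetilde G$ has exponent $(R-2)\nu$. As it contains $O(M^R)$ monomials in $w$, its derivatives on $\Pi_M\mathcal V^\sigma$ are $O(M^{\kappa-3})$.

Let $G$ be $y_n$ or $\|\Pi_Nw\|_s^2$. For $\sigma=s$ it has exponent $0$, so that $B\lesssim M^\kappa$ in Lemma \ref{drift}. For $\sigma=4$, the polynomial $N^{-2s}G$ has exponent $0$. Hence the last term of \eqref{drifteq} is
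$$
\lesssim N^{2s}M^\kappa\|w-\Pi_Mw\|_4\le M^\kappa N^{16-2s}\le M^\kappa\e^{r+4}.
$$
Thus $\widetilde G$ varies by $O(\e^3)$ on $[0,T]$. By Lemma \ref{first} and the bounds for $\sigma=s$,
$$
\widetilde y=y+O\big(\e+\e^{3/4}|\fx|_s\big),\qquad\widetilde G=\|\Pi_N(w+\e g^\bot)\|_s^2+O\big(\e^{3/4}(\e+|\fx|_s)^2\big)\quad\text{for }G=\|\Pi_Nw\|^2_s .
$$
Comparing the times $0$ and $t$ gives the claim.
\end{proof}

\subsection{Estimates in the energy space}\label{ss33}

In this subsection $f=f(x,u)$, and $n_0$ is fixed independently of $M$ and $\e$. All series are considered up to weight $R$. The index $\bj$ is assigned the quantities
$$
\mathtt s_1:=\sum j_i,\qquad\mathtt s_3:=\sum j_i^3,\qquad|\bj|_\infty:=\max\{1,|j_1|,\dots,|j_n|\},\qquad W(\bj):=|\bj|_\infty^{-2}\prod|j_i|^{1/2}.
$$

\begin{definition}
The class $\mathcal A_\pm$ consists of the series \eqref{series} which satisfy, for every $b$ and uniformly in $M$,
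$$
|F_{a\alpha\ell\bj}|\lesssim\la\ell\ra^{-b}\la\mathtt s_1\ra^{-b}\la\mathtt s_3\ra^{\pm1/2}\,W(\bj).
$$
With $\mathcal M:=\sum_jw_jw_{-j}$, we denote by $\mathcal A_\pm[\mathcal M]$ the class of sums $\sum_p\mathcal M^pF^{(p)}$ with $F^{(p)}\in\mathcal A_\pm$.
\end{definition}

\begin{lemma}\label{strong}
The operator $\mathcal L$ maps $\mathcal A_+[\mathcal M]$ into $\mathcal A_-[\mathcal M]$.
\end{lemma}

\begin{proof}
Let $\Omega=\sum k_j\omega_j$ be the divisor of a non-neutral monomial. Put $L_0:=n_0\la\ell\ra$ and $L_{i+1}:=C_1L_i^\tau$ with $C_1$ large. For some $i\le R$, no entry of $\bj$ has modulus in $(L_i,L_{i+1}]$. The restriction $k'$ of $k$ to $j\le L_i$ is nonzero and $|k'|_*\lesssim L_i$, so that $\dist(\sum k'_j\omega_j,8\pi^3\Z)\gtrsim L_i^{-\tau}$. The rest of $\Omega$ is within $O(1/L_{i+1})$ of $8\pi^3\Z$. Hence $|\Omega|\gtrsim\la\ell\ra^{-\tau'}$ for some $\tau'$.

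Since also $\Omega=8\pi^3\mathtt s_3+O(\la\ell\ra)$, we get $|\Omega|\gtrsim\la\mathtt s_3\ra\la\ell\ra^{-\tau'-1}$. Thus $\mathcal L\mathcal A_+\subset\mathcal A_-$. Finally, $\mathcal L$ commutes with multiplication by $\mathcal M$.
\end{proof}

\begin{lemma}\label{bracket}
If $F\in\mathcal A_+[\mathcal M]$ and $\chi\in\mathcal A_-[\mathcal M]$, then $\{F,\chi\}\in\mathcal A_+[\mathcal M]$.
\end{lemma}

\begin{proof}
The classes $\mathcal A_\pm$ are invariant under $\pa_\theta$, $\pa_y$, and $\{\cdot,\mathcal M\}$, since the last operator multiplies a monomial by $4\pi\ii\mathtt s_1$. By the Leibniz rule it suffices to show that $F\chi$ and $\sum_kk\,\pa_{w_k}F\,\pa_{w_{-k}}\chi$ are in $\mathcal A_+$ when $F\in\mathcal A_+$ and $\chi\in\mathcal A_-$. The definition of $W$ gives
$$
W(\bj)W(\bj')\le W(\bj,\bj'),\qquad|k|\,W(\bj,k)\,W(\bj',-k)\le W(\bj,\bj').
$$
In both operations $\ell$, $\mathtt s_1$, and $\mathtt s_3$ add up, and $\la\mathtt s_3\ra^{1/2}\la\mathtt s_3'\ra^{-1/2}\lesssim\la\mathtt s_3+\mathtt s_3'\ra^{1/2}$. The sums over $k$ and over the splittings of $\ell$ are convolutions of rapidly decaying sequences, so they decay rapidly in the total $\mathtt s_1$ and $\ell$.
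\end{proof}

\begin{lemma}\label{arith}
Let $|j_1|\ge\dots\ge|j_n|\ge1$ be integers with $n=1$ or $j_1+j_2\ne0$. Then
$$
j_1^4\lesssim\la\mathtt s_1\ra^4\la\mathtt s_3\ra\prod|j_i|,\qquad\text{that is,}\qquad1\lesssim\la\mathtt s_1\ra^2\la\mathtt s_3\ra^{1/2}W(\bj).
$$
\end{lemma}

\begin{proof}
We may assume $|j_1|>4n\la\mathtt s_1\ra$, so that $|j_2|\ge|j_1|/(2n)>|\mathtt s_1|$. By inserting the additional entry $-\mathtt s_1$, if it is nonzero, we reduce to the case $\mathtt s_1=0$. Then $n\ge3$, and we have to show that $j_1^2\lesssim\la\mathtt s_3\ra\prod_{i=3}^n|j_i|$. Put $j_i:=0$ for $i>n$.

Since $j_1+j_2+j_3=O(|j_4|)$, we have $\mathtt s_3=3j_1j_2j_3+O(j_1^2|j_4|)$. If $|j_4|\le c|j_3|$ with $c$ small, this gives $|\mathtt s_3|\gtrsim j_1^2$.

If $|j_4|>c|j_3|$, let $m:=|j_1+j_2|\ge1$. Then $|j_3+j_4|\lesssim m+|j_5|$, and therefore
$$
\tfrac34mj_1^2\le|j_1^3+j_2^3|\lesssim|\mathtt s_3|+j_3^2(m+|j_5|)\lesssim|\mathtt s_3|+m|j_3j_4|\la j_5\ra .
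$$
Dividing by $m$ gives the claim.
\end{proof}

\begin{lemma}\label{class}
The Taylor series of $\mathcal K$ and $\mathcal P$ are in $\mathcal A_+[\mathcal M]$.
\end{lemma}

\begin{proof}
By Theorem \ref{birk}$(iii)$, the coefficient of $y^\alpha I_{k_1}\cdots I_{k_p}$ in $\mathcal K$, with $k_1$ the largest index, is $O(k_2\cdots k_p)$. In the variables $w$ it is thus $O(1/k_1)$, whereas $W\ge1/k_1$. So $\mathcal K\in\mathcal A_+$.

Next we estimate the map $v$ in \eqref{v}. Translations in $x$ are generated by $\sum2\pi nI_n$. Hence the Taylor series of $v$ has the form
$$
v=\sum v_{\alpha\ell\bj}\,y^\alpha e^{\ii\ell\cdot\theta}w_\bj\,e^{2\pi\ii kx},\qquad k=\mathtt s_1+\sum_{m\in S_+}m\ell_m .
$$
Analyticity of $v:\mathcal V^0\to H^1_0$ and of $v:\mathcal V^{-1}\to H^{-1}_0$ gives, for every $b$,
$$
|v_{\alpha\ell\bj}|\lesssim\la\ell\ra^{-b}\min\Big\{\la k\ra^{-1},\ \la k\ra\prod|j_i|^{-1}\Big\}\lesssim\la\ell\ra^{1-b}|\bj|_\infty^{-1}.
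$$
For the last step, use the first entry of the minimum if $|\bj|_\infty\le C\la k\ra\la\ell\ra$, with $C$ large. Otherwise two entries of $\bj$ are comparable to $|\bj|_\infty$, and we use the second.

Define ${:}w^m{:}$ by $\exp(tw(x)-t^2\mathcal M/2)=\sum_mt^m\,{:}w^m{:}/m!$. Then $w^m$ is a linear combination of the products $\mathcal M^i\,{:}w^{m-2i}{:}$. The generating function is the product over $j>0$ of
$$
\exp\big(tw_je^{2\pi\ii jx}+tw_{-j}e^{-2\pi\ii jx}-t^2w_jw_{-j}\big),
$$
and in this factor the coefficient of $w_jw_{-j}$ is zero. So no monomial of ${:}w^m{:}$ contains both $w_j$ and $w_{-j}$ exactly once.

Expanding $f(x,q_\theta+w+v)$, we are left with showing that $\int_0^1h(\theta,x)\,{:}w^m{:}\,v^p\,dx$ is in $\mathcal A_+$ for smooth $h$. Its coefficients are $O(\la\ell\ra^{-b}\la\mathtt s_1\ra^{-b})$ for every $b$. This suffices if $\bj$ is empty or can be ordered as in Lemma \ref{arith}. Otherwise exactly two entries of $\bj$ have maximal modulus, and they are opposite, say $\pm j$. They cannot both come from ${:}w^m{:}$. So one of them comes from a factor $v$, which yields an additional factor $1/|j|\le W(\bj)$.
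\end{proof}

\begin{proposition}\label{energy}
Let $M:=\lceil\e^{-2(r+4)}\rceil$. Assume that a finite energy solution on $[0,T]$, $T\le\e^{-r}$, satisfies $|\fx(t)|_1\le\e^{1/3}$. Then $\widetilde y$ and $\widetilde I_j$, $j\in S^\bot_+$, $j\le n_0$, vary by $O(\e^3)$ on $[0,T]$, and
\begin{equation}\label{close}
\widetilde y=y+\e g(\theta)+O(\e^2+\e|\fx|_1),\qquad\widetilde I_j=I_j+O(\e^2+\e|\fx|_1).
\end{equation}
\end{proposition}

\begin{proof}
By Lemmas \ref{strong}, \ref{bracket}, \ref{class} and induction, $\mathcal H^{(p)}-\mathcal N\in\mathcal A_+[\mathcal M]$ and $\chi_p\in\mathcal A_-[\mathcal M]$. Since $y_n$ and $I_j$, $j\le n_0$, are in $\mathcal A_+$, the corresponding polynomials $\widetilde G$ are in $\mathcal A_+[\mathcal M]$.

Consider the $n$-linear form in $w$ of an element of $\mathcal A_+$, with $n\ge2$. Let $j_1$ be any entry of $\bj$, and let $j_2$ have the largest modulus among the others. Then $|j_1|\lesssim\la\mathtt s_1\ra|j_2|$. Since $|\mathtt s_3|\lesssim|\bj|_\infty^3$,
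$$
\la\mathtt s_3\ra^{1/2}W(\bj)\lesssim\prod_{i\ge2}|j_i|^{1/2}\lesssim\la\mathtt s_1\ra\,|j_1|^{-1/2}\,|j_2|\prod_{i\ge3}|j_i|^{1/2}.
$$
We have $\sum_{|j|\le M}|j|^{1/2}|w_j|\lesssim(\log M)^{1/2}\|w\|_1$. By Young's inequality, the form is therefore bounded on $H^{-1/2}\times H^1\times\dots\times H^1$ with norm $O((\log M)^n)$. The same holds for $\mathcal M$. For $n\le1$ the coefficients decay rapidly and no logarithm occurs.

Consequently $\dd\widetilde G$, as a map from $\Pi_M\mathcal V^1$ to the dual of $E_{-1/2}$, is $O((\log M)^R)$ together with its derivatives. Lemmas \ref{Y}$(ii)$ and \ref{drift} give
$$
\Big|\frac d{dt}\widetilde G\Big|\lesssim(\log M)^R(\e^{R/8}+M^{-1/2})\lesssim\e^{r+3}.
$$
Finally, \eqref{close} follows from Lemma \ref{first}. The remainder terms of degree two are at most linear in $w$, so they are bounded without logarithm. Those of higher degree contain an additional factor $\e+|\fx|_1\lesssim\e^{1/3}$, which absorbs the logarithms.
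\end{proof}

\section{Adiabatic invariants for the high modes}\label{s4}

No nonresonance condition is used in this section. Its main result is the following.

\begin{proposition}\label{high}
Let $L\ge3$ and $s\ge3L+20$ be integers. There is $N_0$ so that the following holds. Let $u\in C^0([0,T],H^s_0)\cap C^1([0,T],H^{s-3}_0)$ solve \eqref{eq} with $\dist_{H^s}(u(t),\fT_\mu)\le1$. Then for $N_0\le N\le\e^{-1/2}$, $q\in\fT_\mu$, and $t\in[0,T]$,
$$
\|u(t)-q\|_s\lesssim\|\Pi_N(u(t)-q)\|_s+\dist_{H^s}(u(0),\fT_\mu)+(1+t)N^{2-L}.
$$
\end{proposition}

For a large integer $j$ put $\zeta:=2\pi\ii j$ and $U:=\Pi_{j^{3/4}}u$. Let $\mathcal S$ be the class of $j$-dependent functions $m(t,x)$, periodic in $x$, with $|\pa_x^km|\lesssim j^{3k/4}$ for every $k\ge0$. This class is stable under products, composition with smooth functions, and taking primitives of functions with mean zero.

By the equation, $\pa_t^mu$ is continuous and bounded in $H^{s-3m}$ for $3m\le s-1$. By Bernstein's inequality, $\pa_t^m\pa_x^kU\in\mathcal S$ for $m+k\le L+6$. The differential of $X$ at $U$ is $\pa_xA$, where $A$ is the real symmetric operator
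\begin{equation}\label{A}
Ah:=-\pa_x(ah_x)+bh,\qquad a:=1+\e f_{u_xu_x},\qquad b:=6U+\e\big(f_{uu}-\pa_x[f_{uu_x}]\big),
\end{equation}
and the derivatives of $f$ are evaluated at $(x,U,U_x)$. All derivatives of $a$ and $b$ in $(t,x)$ of order at most $L+4$ are in $\mathcal S$. Since $\|u-U\|_{C^3}^2\lesssim j^{-\frac32(s-4)}\le j^{1-L-s}$, Taylor's formula gives
\begin{equation}\label{lin}
u_t=\pa_xAu+c+O(j^{1-L-s}),\qquad c:=X(U)-\pa_xAU\in\mathcal S .
\end{equation}
We define the phase
$$
\phi(t,x):=\int_0^xa^{-1/3}dx'\Big/\int_0^1a^{-1/3}dx' .
$$
Then $\phi_x=1+O(\e)$, and $a\phi_x^3$ does not depend on $x$.

\begin{lemma}\label{wkb}
There is a function $\psi=m\,e^{\zeta\phi}$ with $m-1\in j^{-1}\mathcal S$ so that
$$
\psi_t-A\psi_x=(\ii\vartheta(t)+\varrho)\psi,\qquad\vartheta(t)\in\R,\quad\varrho\in j^{1-L}\mathcal S .
$$
\end{lemma}

\begin{proof}
For $\psi^0=\exp\int_0^xz\,dx'$ one has $A\psi^0_x=Q(z)\psi^0$, where
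$$
Q(z):=-a(z^3+3zz_x+z_{xx})-a_x(z^2+z_x)+bz .
$$
We solve $z_t=\pa_xQ(z)$ approximately by $z=\sum_{k=-1}^L\zeta^{-k}z_k$, where $z_{-1}=\phi_x$, $z_0=0$, and $z_k$ has mean zero for $k\ge1$. The equations at the orders $\zeta^3$ and $\zeta^2$ hold because $(a\phi_x^3)_x=0$. At the order $\zeta^{2-k}$, $1\le k\le L$, the equation is
$$
\pa_tz_{k-2}=\pa_x\big(-3a\phi_x^2z_k+Q_k\big),
$$
where $Q_k$ is a polynomial in $a,b,z_{-1},\dots,z_{k-1}$ and their $x$-derivatives. The left hand side has mean zero. So the equation has a unique periodic solution $z_k$ with mean zero. By induction, $z_k$ involves derivatives of $a,b$ of order at most $k+1$. Hence $z_k\in\mathcal S$, and the residual $z_t-\pa_xQ(z)$ is in $j^{1-L}\mathcal S$ and has mean zero.

Since $\int_0^1z\,dx=\zeta$, the function $\psi^0$ is periodic. It satisfies $\psi^0e^{-\zeta\phi}-1\in j^{-1}\mathcal S$ and
$$
\psi^0_t-A\psi^0_x=(\lambda(t)+\varrho^0)\psi^0,\qquad\lambda:=-Q(z)|_{x=0},\qquad\varrho^0:=\int_0^x(z_t-\pa_xQ(z))\,dx'\in j^{1-L}\mathcal S .
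$$
It remains to remove ${\rm Re}\,\lambda$. The number $\nu(t):=\zeta^{-1}\int_0^1\overline{\psi^0}\psi^0_x\,dx$ is real and equals $1+O(1/j)$. By the symmetry of $A$, the integral of $\overline{A\psi^0_x}\,\psi^0_x$ is real. Therefore
$$
\dot\nu=\frac1{\pi j}\,{\rm Im}\int_0^1\overline{\psi^0_t}\,\psi^0_x\,dx=2\nu\,{\rm Re}\,\lambda+O(j^{1-L}).
$$
Thus $\psi:=\nu^{-1/2}\psi^0$ has the stated properties, with $\vartheta={\rm Im}\,\lambda$.
\end{proof}

\begin{lemma}\label{osc}
Let $m\in\mathcal S$ and $\sigma,K\in\N$. There is $m_\sigma\in\mathcal S$ so that for all $h\in H^\sigma(\T_1)$,
$$
\int_0^1h\,m\,e^{\zeta\phi}dx=(-\zeta)^{-\sigma}\int_0^1\pa_x^\sigma h\ m_\sigma e^{\zeta\phi}dx+O(j^{-K}\|h\|_\sigma).
$$
If $m_x\in\mathcal S$, then $m_\sigma-m\phi_x^{-\sigma}\in j^{-1}\mathcal S$.
\end{lemma}

\begin{proof}
The operator $D:=-(\zeta\phi_x)^{-1}\pa_x$ maps $\mathcal S$ into $j^{-1/4}\mathcal S$. The function $m_1:=\sum_{k=0}^{4K}D^k(m/\phi_x)$ satisfies $\zeta^{-1}\pa_x(m_1e^{\zeta\phi})=me^{\zeta\phi}+O(j^{-K})$. If $m_x\in\mathcal S$, then $m_1-m/\phi_x\in j^{-1}\mathcal S$ and $\pa_xm_1\in\mathcal S$. We integrate by parts and iterate.
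\end{proof}

\noindent
{\em Proof of Proposition \ref{high}.}
Let $Z_j(t):=\int_0^1u\psi\,dx$. When we differentiate $Z_j$ using \eqref{lin} and Lemma \ref{wkb}, the two terms containing $A$ cancel, and
$$
\dot Z_j=\ii\vartheta Z_j+\int_0^1u\varrho\psi\,dx+\int_0^1c\psi\,dx+O(j^{1-L-s}).
$$
By Lemma \ref{osc} with $h=u$ and with $h=1$, both integrals are $O(j^{1-L-s})$. Hence
\begin{equation}\label{adiab}
j^s\big||Z_j(t)|-|Z_j(0)|\big|\lesssim t\,j^{1-L}.
\end{equation}

We now compare the $Z_j$ with the $H^s$ norm. Fix $t$ and $q\in\fT_\mu$, and put $h:=u(t)-q$. Let $\varphi$ be defined like $\phi$, with $u$ in place of $U$. It does not depend on $j$, and $\|\phi-\varphi\|_{C^1}\lesssim j^{-2}$. Put
$$
G_j:=\int_0^1\pa_x^sh\ \varphi_x^{-s}\,e^{2\pi\ii j\varphi}dx,\qquad j\in\Z .
$$
Then $G_{-j}=\overline{G_j}$. By Parseval's identity in the variable $\varphi$, the sum $\sum|G_j|^2$ is comparable to $\|h\|_s^2$. Since $q$ is smooth, $\int q\psi\,dx=O(j^{-K})$ for every $K$. Lemma \ref{osc} thus gives, for large $j$,
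\begin{equation}\label{ZG}
(-\zeta)^sZ_j=G_j+O(j^{-1}\|h\|_s+j^{-L}).
\end{equation}
For $|j|\le N$ we have $G_j=\int_0^1\pa_x^sh\,e^{2\pi\ii jx}dx+O(\e N\|h\|_s)$. Altogether,
$$
\|h\|_s\lesssim\|\Pi_Nh\|_s+\Big(\sum_{j>N}j^{2s}|Z_j(t)|^2\Big)^{1/2}+(\e N^{3/2}+N^{-1/2})\|h\|_s+N^{1-L}.
$$
The third term on the right can be absorbed if $N_0$ is large and $\e$ is small. By \eqref{adiab}, and by \eqref{ZG} at time $0$, the second term is $\lesssim\dist_{H^s}(u(0),\fT_\mu)+(1+t)N^{2-L}$.
\hfill$\square$

\section{Proofs of Theorem \ref{T1} and Theorem \ref{T2}}\label{s5}

We consider $t\ge0$. Negative times are treated in the same way.

\medskip\noindent
{\em Proof of Theorem \ref{T1}.}
With $\kappa$ given by \eqref{param}, put
$$
L:=16\kappa(r+1)+2,\qquad s_*:=3L+20,\qquad N:=\lceil\e^{-1/(16\kappa)}\rceil .
$$
For $s\ge s_*$ both Proposition \ref{low} and Proposition \ref{high} apply, and $\e^{-r}N^{2-L}\le\e$.

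Multiplying $f$ by a cut-off function in $(u,u_x)$, we may assume that it has compact support, without changing the equation near $\fT_\mu$. Let $u$ be the maximal solution given by Proposition \ref{lwp}, and let $D(t):=|\fx(t)|_s$. Then $D(0)\lesssim\e$. Suppose that $D\le\e^{1/3}$ on $[0,T]$, where $T\le\e^{-r}$. By \eqref{v},
$$
\|\Pi_N(u-q_\theta)\|_s\lesssim\|\Pi_Nw\|_s+|\fx|_{s-1}\lesssim|y|+\|\Pi_Nw\|_s+N^{-1}D .
$$
Proposition \ref{high} with $q=q_{\theta(t)}$ and Proposition \ref{low} then give
$$
D(t)\lesssim\e+(\e^{3/8}+N^{-1})D(t),\qquad\forall\,t\in[0,T].
$$
Hence $D\le C\e$ on $[0,T]$, with $C$ independent of $T$ and $\e$. By continuity, the solution exists and satisfies this bound up to the time $\e^{-r}$. It stays in the interior of the region where $f$ was not modified, so it is also the unique solution of the original equation.

By Theorem \ref{T3}$(i)$, for almost every $\mu$ we can take $\tau=8(d+R)^2$ in \eqref{param}. This gives $s_*\le C_0r^2(r+d)^2$.
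\hfill$\square$

\medskip\noindent
{\em Proof of Theorem \ref{T2}.}
Fix $n_0\ge\max S_+$ so that $\omega_j(\mu)\ge j^3$ for $j>n_0$. Let $u$ be a finite energy solution with $u(0)=u_0$. By interpolation, it is continuous in $L^\infty$. Suppose that $\dist_{L^\infty}(u(t),\fT_\mu)\le\e^{3/4}$ on $[0,T]$, where $T\le\e^{-r}$. If $q\in\fT_\mu$ realizes this distance, the energy inequality gives
$$
\tfrac12\|\pa_x(u-q)\|_0^2=H^{kdv}(u)-H^{kdv}(q)+O(\|u-q\|_{L^\infty})\lesssim\e^{3/4}.
$$
So $D(t):=|\fx(t)|_1\le\e^{1/3}$, and Proposition \ref{energy} applies. It yields
$$
|y|\lesssim\e,\qquad I_j\lesssim\e^2+\e D\quad(j\in S^\bot_+,\ j\le n_0).
$$
By \eqref{close} and the identity for $\omega\cdot g$ in Lemma \ref{first},
$$
\mathcal H-\omega\cdot\widetilde y-\e\la\mathcal P_0\ra_\theta=\sum_{j\in S^\bot_+}\omega_j(\mu)I_j+O(\e^2+\e D+D^4).
$$
The left hand side is $O(\e^2)$ at $t=0$, and it exceeds its initial value by at most $O(\e^3)$. Therefore $\sum_{j>n_0}j^3I_j\lesssim\e^2+\e D+D^4$. Altogether $D^2\lesssim\e^2+\e D+D^4$, so $D\le C\e$ on $[0,T]$. By continuity in $L^\infty$, this bound holds for all $t\le\e^{-r}$ for which $u$ is defined.

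To prove existence, we cut off $f$ as before and solve $u_t=\Pi_KX(u)$, $u(0)=\Pi_Ku_0$, in the range of $\Pi_K$. This system conserves $H_\e$, and
$$
\frac d{dt}\,\frac12\|u\|_0^2=\e\int_0^1f_x(x,u)\,dx=O(1).
$$
By the Gagliardo-Nirenberg inequality, its solutions are bounded in $H^1$ on bounded time intervals, uniformly in $K$. They are also uniformly Lipschitz in $H^{-2}$. A subsequence converges, locally uniformly in $(t,x)$ and weakly in $H^1$ at each time, to a finite energy solution of the modified equation. By the first part of the proof, it solves \eqref{eq} for $|t|\le\e^{-r}$.
\hfill$\square$

\section{Linear independence of the frequencies}\label{s6}

We recall some spectral theory from \cite[Appendices B, D, F]{KP}; see also \cite{KST}. For $q\in H^0_0$, let $\lambda_0<\lambda_1^-\le\lambda_1^+<\lambda_2^-\le\dots$ be the periodic eigenvalues of $-\pa_x^2+q$ on $[0,2]$, and let $\Delta$ be the discriminant. The $n$th gap $[\lambda_n^-,\lambda_n^+]$ is a point if and only if $I_n=0$. Its midpoint is denoted by $\lambda_n=\pi^2n^2+o(1)$, and it contains one zero $\dot\lambda_n$ of $\Delta'$. The quantities $\lambda_0$, $\lambda_n$, $(\lambda^+_n-\lambda_n^-)^2$, and $\dot\lambda_n$ are real analytic in $q$, and
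$$
\Delta^2-4=4(\lambda_0-\lambda)\prod_{m\ge1}\frac{(\lambda_m^+-\lambda)(\lambda_m^--\lambda)}{\pi^4m^4},\qquad\Delta'=-\prod_{m\ge1}\frac{\dot\lambda_m-\lambda}{\pi^2m^2}.
$$
For each $j\ge1$ there are points $\sigma^j_m$ in the $m$th gap, $m\ne j$, so that
\begin{equation}\label{psi}
\frac1{2\pi}\oint_{\Gamma_n}\frac{\psi_j\,d\lambda}{\sqrt{\Delta^2-4}}=\delta_{nj},\qquad\psi_j:=\frac2{\pi j}\prod_{m\ne j}\frac{\sigma^j_m-\lambda}{\pi^2m^2}.
\end{equation}
Here $\Gamma_n$ is a circuit around the $n$th gap, and the sign of the root will not matter. The frequencies are given by
\begin{equation}\label{freq}
\omega_j=8\pi j\Big(\lambda_j+\frac{\lambda_0}2-\sum_{m\ne j}(\sigma_m^j-\lambda_m)\Big).
\end{equation}
If all gaps with index outside $S_+$ are closed, we put $\mathcal R(\lambda):=(\lambda-\lambda_0)\prod_{n\in S_+}(\lambda-\lambda_n^-)(\lambda-\lambda_n^+)$. For $j\notin S_+$ we then have
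\begin{equation}\label{psiS}
\frac{\psi_j}{\sqrt{\Delta^2-4}}=\pm\frac{\ii\pi j\,\Sigma_j(\lambda)}{(\lambda-\lambda_j)\sqrt{\mathcal R(\lambda)}},\qquad\Sigma_j(\lambda):=\prod_{n\in S_+}(\lambda-\sigma^j_n).
\end{equation}
The next lemma is a convergent version of the expansion in \cite[Lemma C.7]{KM2}.

\begin{lemma}\label{expansion}
For large $j$ one has $\omega_j^*(\mu)=\sum_{m\ge1,\ m\,{\rm odd}}c_m(\mu)j^{-m}$. The series defines an analytic function of $(1/j,\mu)$ near $\{0\}\times\R^{S_+}_{>0}$. The expansion also holds on $\R^{S_+}_{\ge0}$, and the $c_m$ are continuous there.
\end{lemma}

\begin{proof}
Consider the potentials with Birkhoff coordinates $w_{\pm n}=\xi_n$ for $n\in S_+$, and zero otherwise, where $\xi\in\R^{S_+}$. For large $\lambda$ we have $\Delta=2\cos p$, where
$$
\frac{dp}{d\lambda}=\frac{\prod_{n\in S_+}(\lambda-\dot\lambda_n)}{2\sqrt{\mathcal R(\lambda)}},\qquad p(\lambda_j)=\pi j .
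$$
Since $\lambda_j=\pi^2j^2+o(1)$, the function $p/\sqrt\lambda$ is analytic in $(1/\lambda,\xi)$ and equals $1$ at $1/\lambda=0$. By the implicit function theorem, $\lambda_j/j^2$ is analytic in $(j^{-2},\xi)$.

By \eqref{psi} and \eqref{psiS}, the $d$ lower coefficients of $\Sigma_j$ solve the linear system
$$
\oint_{\Gamma_n}\frac{\Sigma_j(\lambda)\,d\lambda}{(1-\lambda/\lambda_j)\sqrt{\mathcal R(\lambda)}}=0,\qquad n\in S_+ .
$$
At $1/\lambda_j=0$ this system is nonsingular. Indeed, a real polynomial of degree less than $d$ in its kernel has a zero in each of the $d$ gaps, open or closed. So the coefficients of $\Sigma_j$ are analytic in $(j^{-2},\xi)$, and by \eqref{freq} so is $\omega_j/j^3$. Since $\omega_j^*=O(1/j)$ and $\mu_n=\xi_n^2/(2\pi n)$, the lemma follows.
\end{proof}

Put $m_0:=3$ if $c_1$ vanishes identically, and $m_0:=1$ otherwise.

\begin{proposition}\label{indep}
The functions $1$, $\omega_j^*$ $(j\ge1)$, and $c_m$ $(m\ge m_0$, $m$ odd$)$ are linearly independent on every nonempty open subset of $\R^{S_+}_{>0}$.
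\end{proposition}

\begin{proof}
By analyticity and continuity, a linear relation extends to $\R^{S_+}_{\ge0}$. Fix $n\in S_+$ and consider the potentials for which only the $n$th gap is open. We will show that on these potentials $c_1=0$, and that $1$, the $\omega_j$, and $c_3,c_5,\dots$ are linearly independent. This implies the proposition for both values of $m_0$.

\smallskip\noindent
{\em Explicit formulas.} We use \eqref{psi}--\eqref{psiS} with $\{n\}$ in place of $S_+$. Taking the residue at $\lambda_j$ gives $\pi j(\lambda_j-\sigma_n^j)=\pm\sqrt{\mathcal R(\lambda_j)}$. Hence
\begin{equation}\label{onegap}
\omega_n=4\pi n(\lambda_0+\lambda_n^-+\lambda_n^+),\qquad\omega_j-\frac jn\,\omega_n=\pm8\sqrt{\mathcal R(\lambda_j)}\ne0\quad(j\ne n).
\end{equation}
For $\beta>0$, the Weierstrass function with periods $\beta$ and $\ii\pi$ is $\wp=\mathtt e-Z'$, where
$$
Z(a):=\lim_{K\to\infty}\sum_{|m|\le K}\coth(a-m\beta),\qquad Z(a+\beta)=Z(a)+2,\qquad\mathtt e:=\frac13-\sum_{m\ne0}\sinh^{-2}(m\beta).
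$$
The Lam\'e potential $V_\beta(x):=4\beta+2\beta^2(\wp(\beta x+\ii\pi/2)-\mathtt e)$ is real, has period one and mean zero, and has one open gap. In terms of the Weierstrass functions $\sigma$ and $\zeta$, Hermite's solution of $\psi''=(2\wp(z)+\wp(a))\psi$ is $\sigma(z+a)e^{-\zeta(a)z}/\sigma(z)$; see \cite[Chapter XXIII]{WW}. It gives a Floquet solution for $V_\beta$ with eigenvalue $\lambda$ and multiplier $e^{\ii p}$, where
$$
\lambda=4\beta-\beta^2(\wp(a)+2\mathtt e),\qquad\ii p=2a-\beta Z(a).
$$
The bounded band corresponds to $a=\beta/2+\ii\alpha$ and the unbounded one to $a=\ii\alpha$, with $0<\alpha<\pi/2$. On these bands, respectively,
\begin{equation}\label{bands}
p=2\alpha+2\beta\sum_{k\ge1}\frac{\sin2k\alpha}{\sinh k\beta}\in(0,\pi),\qquad p=2\alpha+\beta\cot\alpha+4\beta\sum_{k\ge1}\frac{\sin2k\alpha}{e^{2k\beta}-1}\in(\pi,\infty).
\end{equation}
The three band edges add up to $12\beta-6\mathtt e\beta^2$, and $\mathcal R(\lambda)=-\beta^6\wp'(a)^2/4=\beta^4p''(\alpha)^2/4$.

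For the potential $n^2V_\beta(nx)$ only the $n$th gap is open, and the $j$th closed gap corresponds to $p=\pi j/n$. By \eqref{onegap},
\begin{equation}\label{Lambda}
\omega_n=8\pi n^3(6\beta-3\mathtt e\beta^2),\qquad\Lambda_j:=n^{-3}\Big(\omega_j-\frac jn\,\omega_n\Big)=\pm4\beta^2p''(\alpha)\big|_{p(\alpha)=\pi j/n}.
\end{equation}
By continuity the sign does not depend on $\beta$, and it is $+$ for large $j$. Suppose that a finite linear combination of $1$, $\omega_n$, the $\Lambda_j$, and $c_3,c_5,\dots$ vanishes for all $\beta$. We let $\beta\to\infty$.

\smallskip\noindent
{\em The functions $c_m$.} Up to a nonzero constant factor, $c_m$ is the coefficient of $p^{-m}$ in the Laurent series of $4\beta^2p''$ at $p=\infty$. In particular $c_1=0$, since $p''\,dp=d(p'^2/2)$ has no residue.

Put $x:=\cot\alpha$ and $T:=p/\beta$. For $x>0$, and for complex $|x|\ge2$, the second formula in \eqref{bands} gives
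\begin{equation}\label{upper}
T=x+\frac2\beta\arctan\frac1x+O(e^{-2\beta}),\qquad4\beta^2p''=8\beta^3\big(x+x^3+O(e^{-2\beta})\big).
\end{equation}
For large $\beta$ the first relation can be inverted on $|T|\ge3$. On the circle $|T|=3$,
$$
x+x^3=T+T^3-\frac2\beta(1+3T^2)\arctan\frac1T+O(\beta^{-2}).
$$
For odd $m\ge3$, the coefficient of $T^{-m}$ in $(1+3T^2)\arctan(1/T)$ is $\pm(\frac1m-\frac3{m+2})\ne0$. Hence $c_m/\beta^{m+2}$ has a nonzero limit. We will see next that $\Lambda_j=O(\beta^2)$. Therefore no $c_m$ occurs in the relation.

\smallskip\noindent
{\em The unbounded band.} Fix $j>n$ and put $t_j:=\pi(j/n-1)>0$. Let $\mathcal X(T,\eta)$ be the solution near $(0,0)$ of $\mathcal X-2\eta\arctan\mathcal X=T$. It is holomorphic and odd in $T$. By \eqref{upper}, the equation $p=\pi j/n$ implies $x=\mathcal X(t_j/\beta,1/\beta)+O(e^{-2\beta})$. Moreover
$$
\mathcal X+\mathcal X^3=T+T^3+2\eta(1+3T^2)\arctan T+O(\eta^2).
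$$
Thus $\pm\Lambda_j/8$ equals, up to $O(e^{-\beta})$, the convergent Laurent series $\sum_{m\,{\rm odd}}d_m(\beta)t_j^m$ in $1/\beta$, where
$$
d_1=\beta^2+2\beta+O(1),\qquad d_3=1+\frac{16}{3\beta}+O(\beta^{-2}),
$$
$$
d_m=\pm2\Big(\frac1m-\frac3{m-2}\Big)\beta^{2-m}+O(\beta^{1-m})\quad(m\ge5).
$$
For $j<n$, \eqref{bands} gives $\Lambda_j=O(\beta^3e^{-\beta})$. Discarding exponentially small terms, the relation yields an identity of Laurent series
$$
A+B(6\beta-\beta^2)+\sum_{m\,{\rm odd}}M_md_m(\beta)=0,\qquad M_m:=\sum_{j>n}a_jt_j^m .
$$
Here $A$, $B$, and the $a_j$ are nonzero multiples of the coefficients of $1$, $\omega_n$, and $\Lambda_j$. The powers $\beta^2$ and $\beta$ give $M_1=B$ and $M_1=-3B$, so $B=M_1=0$. The power $\beta^{-1}$ then gives $M_3=0$, the power $\beta^0$ gives $A=0$, and the powers $\beta^{-3},\beta^{-5},\dots$ give $M_5=M_7=\dots=0$. The $t_j$ are positive and distinct, so $a_j=0$ for all $j>n$.

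\smallskip\noindent
{\em The bounded band.} Write the first formula in \eqref{bands} as $p=\varphi+h(\varphi)$, $\varphi=2\alpha$. For large $\beta$ this is a diffeomorphism of the circle, and $h''(\varphi)$ is an odd function of $p$ with Fourier coefficients
$$
b_m=\frac1{2\pi}\int_0^{2\pi}h''(\varphi)\,e^{-\ii m(\varphi+h(\varphi))}(1+h'(\varphi))\,d\varphi .
$$
Put $\rho:=\beta/\sinh\beta$ and $z:=\rho e^{\ii\varphi}$. Since $h$ is holomorphic for $|{\rm Im}\,\varphi|<\beta$, we may move the contour to $|z|=1$. There $\ii h$, $h'$, and $-\ii h''$ are all equal to $z+O(1/\beta)$, because $\sinh^k\beta\le\sinh k\beta$. Hence $|b_m|\le(C\rho)^m$ for all $m\ge1$, and
$$
\lim_{\beta\to\infty}\rho^{-m}b_m=\frac1{2\pi}\oint z^{-m}e^{-mz}(1+z)\,dz=\ii\,\frac{(-m)^{m-1}}{m!}\ne0 .
$$
By \eqref{Lambda}, what remains of the relation has the form
$$
\sum_{m\ge1}b_m\sum_{j=1}^{n-1}a_j\sin\frac{\pi mj}n=0 .
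$$
If one of the inner sums were nonzero, the first such term would dominate as $\beta\to\infty$. So they all vanish. The discrete sine transform is invertible, hence $a_j=0$ for $j<n$.
\end{proof}

\section{Measure estimates}\label{s7}

In this section we prove Theorem \ref{T3}. Fix $n\in\N$ and a closed cube $\mathcal C\subset\R^{S_+}_{>0}$. Let $\mathcal B$ be the Banach space of bounded holomorphic functions on a small connected complex neighborhood of $\mathcal C$. By Lemma \ref{expansion}, for large $j$,
$$
\omega_j^*=j^{-m_0}\mathcal G(j^{-2}),\qquad\mathcal G(x):=\sum_{i\ge0}c_{m_0+2i}\,x^i,
$$
where $\mathcal G$ is holomorphic near $0$ with values in $\mathcal B$.

\begin{lemma}\label{compact}
Consider the real linear combinations $F=a_0+\sum_{j\in J}a_j\omega^*_j$ with $J\subset\N$, $1\le|J|\le n$. They satisfy
\begin{equation}\label{lower}
\|F\|_{\mathcal B}\gtrsim(\max J)^{-3n}\max_{j\in J}|a_j| .
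\end{equation}
The closure $\mathcal F$ of the set of those with $\|F\|_{\mathcal B}=1$ is compact. Each element of $\mathcal F$ is a linear combination of at most $n+1$ of the functions in Proposition \ref{indep}.
\end{lemma}

\begin{proof}
Take a sequence of such functions with norm one. Along a subsequence, $J=J^0\cup\{j_1,\dots,j_k\}$, where $J^0$ and $k$ are fixed and all $j_i\to\infty$. Put $x_i:=j_i^{-2}$. The span of the $\omega^*_{j_i}$ is the span of the divided differences $\mathcal G[x_1,\dots,x_i]$, $1\le i\le k$, and these converge to $c_{m_0},\dots,c_{m_0+2k-2}$.

Together with $1$ and the $\omega^*_j$, $j\in J^0$, the divided differences thus form a basis converging to a linearly independent family, by Proposition \ref{indep}. So the coordinates of $F$ in this basis are bounded along the subsequence. This proves the claims on $\mathcal F$. Since $|x_i-x_{i'}|\ge(\max J)^{-3}$ for $i\ne i'$ and $m_0\le3$, it also gives $|a_j|\lesssim(\max J)^{3n}$ along the subsequence. As the sequence was arbitrary, \eqref{lower} follows.
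\end{proof}

\begin{lemma}\label{sublevel}
The following estimates hold uniformly for $F\in\mathcal F$ and small $\delta>0$.

\noindent
$(i)$ Almost every point of $\mathcal C$ has a neighborhood in which $\{|F|\le\delta\}$ has measure $O(\delta^{1/n})$.

\noindent
$(ii)$ For any $0<\eta<1/4$ there is $a>0$ so that $\{\mu\in\mathcal C:|F(\mu)|\le\delta\}$ has $(d-1+3\eta)$-dimensional Hausdorff content $O(\delta^a)$.
\end{lemma}

\begin{proof}
$(i)$ If at most $n+1$ analytic functions are linearly independent, then so are their $n$-jets outside a proper analytic subset. This is the generalized Wronskian criterion \cite{BoD}. Only countably many families occur in Lemma \ref{compact}. So at almost every point, no element of $\mathcal F$ has a vanishing $n$-jet. By compactness, $\max_{|\alpha|\le n}|\pa^\alpha F|\ge c>0$ near such a point, uniformly in $F$. On each ball of a fixed small radius, some directional derivative of $F$ of order at most $n$ is then bounded away from zero. The one-dimensional sublevel set estimate and Fubini's theorem give the claim.

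$(ii)$ By compactness and analyticity, there are $K$ and $c>0$ so that $\max_{|\alpha|\le K}|\pa^\alpha F|\ge c$ on $\mathcal C$ for all $F\in\mathcal F$. Put $\delta_i:=\delta^{\eta^i}$, and let $\delta$ be so small that $\delta_K<c$. If $|F(\mu)|\le\delta$, there is a smallest $i\in\{1,\dots,K\}$ so that some derivative of order $i$ exceeds $\delta_i$ in modulus at $\mu$. Then $\mu$ belongs to one of boundedly many sets of the form
$$
\{|G|\le\rho,\ |\nabla G|>\rho^\eta\},\qquad G=\pa^\alpha F,\quad|\alpha|=i-1,\quad\rho=\delta_{i-1}.
$$
Divide $\mathcal C$ into cubes whose side is a small multiple of $\rho^\eta$. On each cube meeting this set, one partial derivative of $G$ has modulus $\gtrsim\rho^\eta$. Within these cubes, the set $\{|G|\le C\rho\}$ therefore has total measure $O(\rho^{1-2\eta})$. So our set is covered by $O(\rho^{1-2\eta-d})$ cubes of side $\rho$, and its content is $\lesssim\rho^\eta\le\delta^{\eta^K}$.
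\end{proof}

\noindent
{\em Proof of Theorem \ref{T3}$(i)$.}
For $m\in\Z$ and $k\ne0$ with at most $n$ nonzero entries, let
$$
F_{k,m}:=8\pi^3m+\sum_jk_j\omega_j^*,\qquad B_{k,m}:=\{\mu\in\mathcal C:|F_{k,m}(\mu)|\le|k|_*^{-\tau}\}.
$$
A point of $\mathcal C\setminus{\rm D}(n,\tau)$ either is a zero of some $F_{k,m}$ or lies in infinitely many sets $B_{k,m}$. The zero sets are proper analytic subsets, so their union has dimension at most $d-1$.

The set $B_{k,m}$ is empty unless $|m|\lesssim|k|_*$. The number of such pairs with $|k|_*\le L$ is $O(L^{2n+1})$, so the sum of $|k|_*^{-b}$ over them converges for $b>2n+1$. By \eqref{lower}, $B_{k,m}\subset\{|F|\le C|k|_*^{3n-\tau}\}$ for some $F\in\mathcal F$.

For $\tau=8n^2$ we have $(\tau-3n)/n>2n+1$. By Lemma \ref{sublevel}$(i)$ and the Borel-Cantelli lemma, almost every point of $\mathcal C$ is in ${\rm D}(n,8n^2)$.

Given $\eta$, choose $\tau$ with $a(\tau-3n)>2n+1$. By Lemma \ref{sublevel}$(ii)$, the contents of the sets $B_{k,m}$ are summable. Hence $\mathcal C\setminus{\rm D}(n,\tau)$ has dimension at most $d-1+3\eta$. Letting $\eta\to0$, we see that $\mathcal C\setminus\bigcup_\tau{\rm D}(n,\tau)$ has dimension at most $d-1$. It remains to take the union over $n$ and over countably many cubes.
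\hfill$\square$

\medskip\noindent
{\em Proof of Theorem \ref{T3}$(ii)$.}
Let $\omega\cdot\ell=0$, $\ell\ne0$, and suppose that one of the two conclusions holds with $r=1$ for a density $f(x,u)$. The solution with $u_0=q_{\theta_0}$ satisfies $|\fx|_1\lesssim\e$. Hence
$$
\dot\theta=\omega+O(\e),\qquad\dot y=-\e\nabla\mathcal P_0(\theta)+O(\e^2).
$$
Letting $\e\to0$ for fixed $T$, we find that $\int_0^T\nabla\mathcal P_0(\theta_0+\omega t)\,dt$ is bounded uniformly in $T$ and $\theta_0$. Its $\ell$th Fourier coefficient in $\theta_0$ is $\ii T\ell\,\widehat{\mathcal P}_0(\ell)$. So $\widehat{\mathcal P}_0(\ell)=0$, and it suffices to find $f$ for which this coefficient is nonzero.

Let $Q(\theta):=q_\theta(0)$. By the trace formula, $Q=\lambda_0+\sum_{n\in S_+}(\lambda_n^-+\lambda_n^+-2\nu_n)$, where $\nu_n\in[\lambda_n^-,\lambda_n^+]$ are the Dirichlet eigenvalues of $q_\theta$. Exactly one potential of the isospectral torus $\fT_\mu$ has $\nu_n=\lambda_n^-$ for all $n$ \cite{MvM}. So $Q$ attains its maximum at a single point. If $h\ge0$ is a smooth bump function, concentrated near $\max Q$ and positive there, it follows that $\widehat{h\circ Q}(\ell)\ne0$.

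We have $q_\theta(x)=Q((\theta_n+2\pi nx)_{n\in S_+})$. For $f=e^{-2\pi\ii x\sum n\ell_n}h(u)$ this gives $\widehat{\mathcal P}_0(\ell)=\widehat{h\circ Q}(\ell)\ne0$. The real or the imaginary part of this function is the required density.

Finally we determine the dimension of the resonant set. It is at most $d-1$ by $(i)$. If $d\ge2$, the quotient of two tangential frequencies is not constant, by Proposition \ref{indep}. It therefore takes a rational value on a hypersurface. If $S_+=\{n\}$, then $\omega_n$ is positive for small $\mu$, and by \eqref{Lambda} it is negative for large $\beta$. So it has a zero.
\hfill$\square$

\appendix

\section{A local existence result}

Results of the following type are proved in \cite{Mi,Ia} for special classes of densities. We include the proof by a weighted energy for the class needed here.

\begin{proposition}\label{lwp}
Let $f$ be smooth with compact support, let $\e$ be small, and let $s\ge12$ be an integer. For $u_0\in H^s_0$ there is $T>0$, depending on $u_0$ only through a bound for $\|u_0\|_s$, so that \eqref{eq} has a unique solution in $C^0([-T,T],H^s_0)\cap C^1([-T,T],H^{s-3}_0)$ with $u(0)=u_0$.
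\end{proposition}

\begin{proof}
The substitution $(t,x)\mapsto(-t,-x)$ preserves the class of equations, so it suffices to construct solutions for $t\ge0$. Since $X:H^\sigma_0\to H_0^{\sigma-3}$ is smooth for $\sigma\ge4$, the parabolic equation $u_t=X(u)-\delta\pa_x^4u$, $0<\delta\le1$, has a local solution in $H^s_0$. It is smooth for $t>0$ and exists as long as its $H^s$ norm is bounded.

Put $h:=\pa_x^su$ and $a:=1+\e f_{u_xu_x}(x,u,u_x)\in[\frac12,2]$. By \eqref{A} and the chain rule,
$$
h_t=-ah_{xxx}-(s+2)a_xh_{xx}+ch_x+\varrho-\delta h_{xxxx},
$$
where $\|a\|_{C^3}$, $\|a_t\|_{L^\infty}$, $\|c\|_{C^1}$, and $\|\varrho\|_0$ are bounded in terms of $\|u\|_s$. Let
$$
E:=\int_0^1a^\gamma h^2dx,\qquad\gamma:=\frac{2s+1}3 .
$$
It is comparable to $\|u\|_s^2$. After integration by parts, the first two terms of the equation contribute to $\dot E$ the quantity
$$
\big(2(s+2)-3(\gamma+1)\big)\int_0^1a^\gamma a_xh_x^2\,dx+O(\|h\|_0^2)=O(\|h\|_0^2).
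$$
By interpolation, the contribution of the last term is bounded above by $O(\delta\|h\|_0^2)$. Hence $\dot E\le C(\|u\|_s)$, uniformly in $\delta$. Letting $\delta\to0$ along a subsequence, we obtain a solution of \eqref{eq} on an interval $[0,T]$. It is bounded and weakly continuous in $H^s$, continuous in $H^{s-1}$, and satisfies $E(t)\le E(0)+Ct$.

The difference $h$ of two such solutions satisfies $h_t=\pa_x(-\pa_x(\bar ah_x)+\bar bh)$, where $\bar a,\bar b$ are averages of the coefficients in \eqref{A}. The same computation with $s=0$ gives $|\frac d{dt}\int\bar a^{1/3}h^2dx|\lesssim\|h\|_0^2$. This proves uniqueness in both time directions.

Weak continuity and the inequality $E(t)\le E(0)+Ct$ imply that $u$ is right continuous in $H^s$ at $t=0$. By uniqueness it is right continuous at every time, and by time reversal it is left continuous. The equation then gives $u\in C^1(H^{s-3}_0)$.
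\end{proof}

\end{document}
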